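# Multiplicity of Optimal Dirichlet Eigenvalues in the High-Dimensional Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the subsets of $\mathbb R^d$ of given volume that minimize the $k$-th eigenvalue of the Dirichlet Laplacian. A long-standing conjecture states that they satisfy $\lambda_{k-1}=\lambda_k$ whenever $k\ge2$. We prove it for every $k$ in all dimensions $d\ge k(k+1)/2$, with no regularity assumption on the optimal set. If the conjecture fails, the $k$-th eigenfunction locally minimizes a penalized energy containing a positive nonlocal term. After a reflection, we show that such a minimizer has constant sign, which is absurd. We also disprove, in all large dimensions, the conjecture that a union of two balls minimizes $\lambda_{d+2}$.

## 1. Introduction

### 1.1. Foreword

Let $d,k\ge2$, and let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be the Dirichlet eigenvalues of a set $\Omega\subset\mathbb R^d$. We are concerned with the problem

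$$\min\{\lambda_k(\Omega):\ \Omega\subset\mathbb R^d\text{ quasi-open},\ |\Omega|=1\}.\tag{1.1}$$

Optimal sets exist by theorems of Bucur [7] and Mazzoleni and Pratelli [19]. The infimum over open sets has the same value, so open minimizers are also optimal for (1.1).

For $k=2$ the optimal set consists of two equal balls, and $\lambda_1=\lambda_2$. The *multiplicity conjecture* [13, Open problem 1] asserts that, for every $k\geq2$, every optimal set satisfies

$$\lambda_{k-1}(\Omega)=\lambda_k(\Omega).\tag{1.2}$$

Our main result proves it, for each $k$, in all but finitely many dimensions.

**Theorem 1.1.** *Let $k\ge2$ and $d\ge k(k+1)/2$. Then every optimal set for (1.1) satisfies (1.2).*

The second result concerns the only other index for which an explicit disconnected minimizer has been proposed in every dimension. Let $j_\nu$ be the first positive zero of the Bessel function $J_\nu$. Let $\Theta_d$ be the union of two disjoint balls of radii $1$ and $j_{d/2-1}/j_{d/2}$, so that $\lambda_{d+2}(\Theta_d)=j_{d/2}^2$. The *two-ball conjecture* states that $\Theta_d$ minimizes $\lambda_{d+2}$ among sets of its volume; see [3] and [9]. We show that it is false.

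**Theorem 1.2.** *There are $c>0$ and $d_0$ such that, for every $d\ge d_0$, some bounded connected open set $\Omega_d\subset\mathbb R^d$ satisfies*

$$\lambda_{d+2}(\Omega_d)<\lambda_{d+2}(\Theta_d),\qquad|\Omega_d|\le(1-c)|\Theta_d|.$$

### 1.2. Motivation and background

The evidence for both conjectures is numerical and comes from low dimensions [21, 2, 3]. Rigorous information on optimal sets with $k\ge3$ is limited. Wolf and Keller [23] described the disconnected ones, and van den Berg and Iversen [22] bounded the number of components. Recently Dai and Zhao [9] proved that the ball is a local minimizer of $\lambda_{d+1}$.

As for (1.2), it is known to hold for a smooth optimal set whose $k$-th eigenvalue is multiple [13, Section 2.5]. The difficulty is to exclude a simple eigenvalue. In dimension one this cannot be done, since an interval minimizes every $\lambda_k$. We know of no earlier proof of (1.2), for any $k\ge3$, that is free of assumptions on the optimal set.

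Shape derivatives are hard to use here, because optimal sets are not known to be smooth. Bucur, Mazzoleni, Pratelli and Velichkov [8] showed that some $k$-th eigenfunction is Lipschitz. Kriventsov and Lin [15] showed that the reduced boundary is analytic, but their theorem leaves a set of cusp points uncontrolled. At such points the positive and negative phases of an eigenfunction may meet.

A related sign question arises in the work of Mazzoleni, Moraschi and Ruffini [18] on the Dirichlet integral perturbed by a small Coulomb energy. That nonlocal term rewards changes of sign. They penalize the volume, exploit quasi-minimality, and compare the optimal function with its positive part. The nonlocal reward turns out to be too small to cover the local cost, so the optimal function has a sign.

We use a penalized energy of the same form as theirs for (1.1), where a sign is a contradiction. The nonlocal term now comes from the first $k-1$ eigenfunctions, and it has no small coefficient. We make it negligible by parity instead, and we take the positive part of a difference quotient of the optimal function.

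### 1.3. Detailed strategy

Suppose that an optimal set has $\lambda_{k-1}<\lambda_k$, and let $u$ be a $k$-th eigenfunction.

1. We show that $u$ locally minimizes the sum of a local energy, a positive nonlocal quadratic form, and the volume penalization of Aguilera, Alt and Caffarelli [1]. This is the structure studied in [18]. That a spectral gap yields quasi-minimality was already used in [8].

2. We cut the set along a hyperplane and reflect one half. This produces an optimal set whose first $k$ eigenfunctions are even. The reflection method is due to Lopes [16], and Mariş [17] combined it with the Borsuk–Ulam theorem to treat several constraints. Only this step needs $d\ge k(k+1)/2$.

3. We translate $u$ by $t$ and by $-t$ across the hyperplane. We then take the maximum of the translates on one side and their minimum on the other. This is a polarization [6, 4], so it preserves the local energy and the volume. By parity, its nonlocal energy is $o(t^2)$.

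4. It follows that the positive part of a difference quotient of $u$ almost solves the eigenvalue equation. A logarithmic test function, as in [5], shows that $u$ is monotone on each side of the hyperplane. Hence $u$ has a sign.

For Theorem 1.2 we use solids of revolution. As $d\to\infty$, their spectrum is governed by a one-dimensional Schrödinger operator, much as for narrow strips [12]. The two balls become two harmonic wells, and we show that these wells bind. Exponentially small binding of this kind was used for Lieb–Thirring inequalities in [11].

**Remark 1.3.** We do not prove the multiplicity conjecture for $d<k(k+1)/2$. In that range we only obtain a weaker statement: (1.2) can always be achieved by removing a null set from an optimal set (Proposition A.1). We have not estimated the constant $d_0$ in Theorem 1.2.

**Structure of the paper.** Section 2 fixes the setting. Sections 3 and 4 contain points 1 and 2. Section 5 contains points 3 and 4 and the proof of Theorem 1.1. Section 6 proves Theorem 1.2 and can be read independently.

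## 2. Preliminaries

In Sections 2–5 we fix $d,k\ge2$ and write $\lambda$ for the minimum in (1.1). Functions are real, and $\|\cdot\|$ is the $L^2$ norm. For $v,w\in H^1(\mathbb R^d)$ we set

$$q(v,w)=\int_{\mathbb R^d}(\nabla v\cdot\nabla w-\lambda vw)\,dx,\qquad q(v)=q(v,v).$$

### 2.1. Quasi-open and measurable sets

We refer to [14] for quasi-open sets and the spaces $H^1_0(\Omega)$. For a measurable set $A$ of finite measure, let

$$H(A)=\{v\in H^1(\mathbb R^d):\ v=0\text{ a.e. outside }A\}.$$

This space is closed in $H^1$ and compactly embedded in $L^2$. We denote by $\widetilde\lambda_j(A)$ the eigenvalues of the Dirichlet integral on $H(A)$. If $\Omega$ is quasi-open, then $H^1_0(\Omega)\subset H(\Omega)$, so $\widetilde\lambda_j(\Omega)\le\lambda_j(\Omega)$.

The minimality of $\lambda$ will be used in the following form.

**Lemma 2.1.** *Every $k$-dimensional subspace $E\subset H(A)$ contains a function $z\ne0$ with*

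$$q(z)\ge\frac{2\lambda}{d}(1-|A|)\,\|z\|^2.$$

*Proof.* Take a basis $z_1,\dots,z_k$ of $E$, with quasi-continuous representatives. The set $\omega=\bigcup_j\{z_j\ne0\}$ is quasi-open, $|\omega|\le|A|$, and $E\subset H_0^1(\omega)$. By scaling and convexity,

$$\max_{z\in E\setminus\{0\}}\frac{\|\nabla z\|^2}{\|z\|^2}\ge\lambda_k(\omega)\ge\lambda|A|^{-2/d}\ge\lambda+\frac{2\lambda}d(1-|A|).\qquad\square$$

**Definition 2.2.** A measurable set $A$ is a *gap set* if

$$|A|\le1,\qquad\widetilde\lambda_{k-1}(A)<\lambda,\qquad\widetilde\lambda_k(A)\le\lambda.$$

An *optimal function* of $A$ is a nonzero $u\in H(A)$ such that $q(u,v)=0$ for all $v\in H(A)$.

By Lemma 2.1, a gap set has $|A|=1$ and $\widetilde\lambda_k(A)=\lambda$. In particular it has an optimal function. An optimal set that violates (1.2) is a gap set, so our aim is to show that gap sets do not exist.

### 2.2. Interior sets

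Since $A$ need not be open, we need a substitute for its compact subsets. We call a measurable set $K$ *interior* to $A$ if some $\tau\in H(A)$ satisfies $|\tau|\ge1$ a.e. on $K$. Finite unions of interior sets are interior.

Let $H_c(A)$ be the vector space of bounded functions $v\in H(A)$ for which $\{v\ne0\}$ is interior to $A$. For every $v\in H(A)$, the truncations

$$T_\delta v=\operatorname{sgn}(v)\min\{(|v|-\delta)^+,\,1/\delta\}\tag{2.1}$$

belong to $H_c(A)$ and converge to $v$ in $H^1$ as $\delta\to0$.

**Lemma 2.3.** *If $K$ is interior to $A$ and $e$ is a unit vector, then $|K\setminus(A+te)|=o(t^2)$ as $t\to0$.*

*Proof.* Let $F_t=K\setminus(A+te)$ and $D_t\tau=(\tau-\tau(\cdot-te))/t$. For a.e. $x\in F_t$ we have $|\tau(x)|\ge1$ and $\tau(x-te)=0$. Therefore

$$|F_t|\le t^2\int_{F_t}|D_t\tau|^2\,dx.$$

Since $D_t\tau\to\partial_e\tau$ in $L^2$, this first gives $|F_t|\to0$. The same convergence then shows that the integral tends to zero. $\square$

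## 3. The auxiliary problem

Let $A$ be a gap set and $u$ an optimal function of $A$. A *negative frame* is a family $w_1,\dots,w_{k-1}\in H(A)$ with

$$q(w_i,w_j)=-\delta_{ij}.$$

Suitable multiples of the first $k-1$ eigenfunctions form one. Negative definiteness is an open condition. Hence any family in $H(A)$ that is close enough in $H^1$ to a negative frame spans a space containing a negative frame. In particular, by (2.1), there are negative frames in $H_c(A)$.

Given a negative frame, we set

$$K_0=\bigcup_{j<k}\{w_j\ne0\},\qquad\mathcal N(v)=\sum_{j<k}q(v,w_j)^2.$$

For $\eta\in(0,1)$, let $f_\eta(s)=\eta(s-1)$ if $s\le1$, and $f_\eta(s)=(s-1)/\eta$ if $s\ge1$. The auxiliary energy is

$$\mathcal E(v)=q(v)+\mathcal N(v)+f_\eta\big(|K_0\cup\{v\ne0\}|\big),\qquad v\in H^1(\mathbb R^d).$$

Observe that $q(u)=\mathcal N(u)=0$.

**Proposition 3.1.** *For every negative frame there are $r>0$ and $\eta\in(0,1)$ such that $\mathcal E(v)\ge0$ whenever $\|v-u\|_{H^1}\le r$.*

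*Proof.* Put $\widehat v=v+\sum_{j<k}q(v,w_j)w_j$. Then

$$q(\widehat v,w_j)=0\quad(j<k),\qquad q(\widehat v)=q(v)+\mathcal N(v).$$

Moreover $\widehat v\to u$ in $H^1$ as $v\to u$ in $H^1$.

The functions $w_1,\dots,w_{k-1},u$ are linearly independent, because $u$ is nonzero and $q$-orthogonal to the frame. We can therefore choose $r$ and $\eta$ so that $\|v-u\|_{H^1}\le r$ implies $q(\widehat v)\ge-1$ and

$$\eta\le\frac{2\lambda}d\|z_a\|^2\le\frac1\eta\quad\text{for all unit vectors }a\in\mathbb R^k,\qquad\text{where } z_a=\sum_{j<k}a_jw_j+a_k\widehat v.$$

For such $v$ and $a$,

$$q(z_a)=-\sum_{j<k}a_j^2+a_k^2\,q(\widehat v)\le q(\widehat v).$$

Let $s=|K_0\cup\{v\ne0\}|$, which we may assume to be finite. Apply Lemma 2.1 to the span of $w_1,\dots,w_{k-1},\widehat v$. It gives a unit vector $a$ such that

$$q(v)+\mathcal N(v)\ge q(z_a)\ge\frac{2\lambda}d\|z_a\|^2(1-s)\ge-f_\eta(s).\qquad\square$$

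The first consequence is that an optimal function uses all the available volume.

**Lemma 3.2.** *Every optimal function of a gap set $A$ is nonzero a.e. in $A$.*

*Proof.* Otherwise, let $x_0$ be a density point of $A\cap\{u=0\}$. Since $d\ge2$, there are Lipschitz functions $0\le\zeta_n\le1$, each equal to $1$ near $x_0$, with $\|\zeta_n\|_{H^1}\to0$. For bounded $w\in H^1$ we have $(1-\zeta_n)w\to w$ in $H^1$.

Starting from a negative frame in $H_c(A)$, we thus obtain one that vanishes near $x_0$. For this frame $|K_0\cup\{u\ne0\}|<1$. Hence $\mathcal E(u)<0$, contrary to Proposition 3.1. $\square$

Thus $\mathcal E(u)=0$, and $u$ is a local minimizer of $\mathcal E$. The second consequence is that competitors of small energy almost solve the equation.

**Lemma 3.3.** *Fix a negative frame, and let $r$ be as in Proposition 3.1. There is a constant $C$ with the following property. Suppose that*

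$$\|v-u\|_{H^1}\le r/2,\qquad q(v)=0,\qquad|\{v\ne0\}|=1.$$

*Then, for every set $K\supset K_0$ of finite measure and every $\psi\in H(K)$,*

$$|q(v,\psi)|\le C\big(\mathcal N(v)+|K\cap\{v=0\}|\big)^{1/2}\|\psi\|_{H^1}.$$

*Proof.* Assume $\|\psi\|_{H^1}=1$, and define $\sigma\geq0$ by $\sigma^2=\mathcal N(v)+|K\cap\{v=0\}|$. Let $0<\varepsilon\le r/2$. We have

$$\mathcal N(v\pm\varepsilon\psi)\le2\sigma^2+C\varepsilon^2,\qquad|K_0\cup\{v\pm\varepsilon\psi\ne0\}|\le1+\sigma^2.$$

Proposition 3.1 therefore gives

$$0\le\mathcal E(v\pm\varepsilon\psi)\le\pm2\varepsilon\,q(v,\psi)+C(\varepsilon^2+\sigma^2).$$

If $\sigma\le r/2$, divide by $\varepsilon$ and let $\varepsilon\to\sigma$. If $\sigma>r/2$, the claim follows from the boundedness of $q$ on $H^1$. $\square$

## 4. A surgery result

We write $x=(x',y)\in\mathbb R^{d-1}\times\mathbb R$. The words *even*, *odd* and *symmetric* refer to the reflection $y\mapsto-y$.

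**Proposition 4.1.** *Let $d\ge k(k+1)/2$. If a gap set exists, then there is a symmetric gap set that has an even optimal function and a negative frame of even functions.*

*Proof.* Let $A$ be a gap set, and let $u_1,\dots,u_k$ be orthonormal eigenfunctions for $\widetilde\lambda_1(A),\dots,\widetilde\lambda_k(A)$. For $(a,\xi)\in\mathbb S^d\subset\mathbb R\times\mathbb R^d$, define a symmetric $k\times k$ matrix by

$$M_{ij}(a,\xi)=\int_{\mathbb R^d}\operatorname{sgn}(a+\xi\cdot x)\,(\nabla u_i\cdot\nabla u_j-\lambda u_iu_j)\,dx.$$

We have $M(-a,-\xi)=-M(a,\xi)$, and $M$ is continuous by dominated convergence. Its target has dimension $k(k+1)/2\le d$. By the Borsuk–Ulam theorem, $M(a,\xi)=0$ at some point of $\mathbb S^d$. There $\xi\ne0$, because $M_{11}(\pm1,0)=\pm(\widetilde\lambda_1(A)-\lambda)\ne0$.

After a rigid motion, the hyperplane $\{a+\xi\cdot x=0\}$ is $\{y=0\}$, and $|A\cap\{y>0\}|\le1/2$. Set

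$$A^\sharp=\{(x',y):(x',|y|)\in A\},\qquad u_j^\sharp(x',y)=u_j(x',|y|).$$

Then $|A^\sharp|\le1$ and $u_j^\sharp\in H(A^\sharp)$. The two half-spaces contribute equally to $q(u_i,u_j)$, so

$$q(u_i^\sharp,u_j^\sharp)=q(u_i,u_j)=(\widetilde\lambda_i(A)-\lambda)\,\delta_{ij}.\tag{4.1}$$

In particular $u_1^\sharp\ne0$, so $A\cap\{y>0\}$ has positive measure. Lemma 3.2, applied to $u_k$, gives $u_k^\sharp\ne0$. Together with (4.1), this shows that $u_1^\sharp,\dots,u_k^\sharp$ are linearly independent. By the min-max principle $A^\sharp$ is a gap set. Multiples of $u_1^\sharp,\dots,u_{k-1}^\sharp$ form an even negative frame.

Finally, let $\mu$ be the $k$-th eigenvalue of the Dirichlet integral on the even functions in $H(A^\sharp)$. We have $\mu\le\lambda$ by (4.1), and $\mu\ge\lambda$ by Lemma 2.1. A corresponding eigenfunction $u$ satisfies $q(u,v)=0$ for all even $v\in H(A^\sharp)$. The same holds for odd $v$ by parity, so $u$ is an optimal function. $\square$

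## 5. Constant sign of the optimal function

In this section $A$ is a symmetric gap set with an even optimal function $u$ and an even negative frame. The truncations (2.1) preserve evenness, so we may take the frame in $H_c(A)$. Then $K_0$ is interior to $A$.

Let $e$ be the unit vector in the $y$ direction, and put $u_{\pm t}(x)=u(x\pm te)$. For $t>0$ define

$$p_t=\frac{(u_t-u_{-t})^+}{2t}.$$

Then $p_t\in H^1(\mathbb R^d)$, and $p_t\to(\partial_yu)^+$ in $L^2$ as $t\to0$.

### 5.1. Testing with the positive part

**Lemma 5.1.** *Let $K\supset K_0$ be interior to $A$. As $t\to0$,*

$$|q(p_t,\psi)|\le o(1)\,\|\psi\|_{H^1},\qquad\text{uniformly for }\psi\in H(K\cap\{y>0\}).$$

*Proof.* *Step 1: the translates.* Let $\psi\in H(K)$. Then $q(u_{\pm t},\psi)=q(u,\psi(\cdot\mp te))$. We apply Lemma 3.3 with $v=u$ and the set $K_0\cup(K\pm te)$. By Lemmas 3.2 and 2.3, the part of this set where $u$ vanishes has measure $|(K\pm te)\setminus A|=o(t^2)$. Hence

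$$|q(u_{\pm t},\psi)|\le o(t)\,\|\psi\|_{H^1},\qquad\text{uniformly for }\psi\in H(K).\tag{5.1}$$

*Step 2: the competitor.* Since $u$ is even, the reflection exchanges $u_t$ and $u_{-t}$. So $u_t-u_{-t}$ is odd and has zero trace on $\{y=0\}$. It follows that

$$v_t=\frac{u_t+u_{-t}}2+\operatorname{sgn}(y)\,\frac{|u_t-u_{-t}|}2\tag{5.2}$$

belongs to $H^1(\mathbb R^d)$, and that $v_t\to u$ in $H^1$. For $y>0$,

$$v_t(x',y)=\max\{u_t,u_{-t}\}(x',y),\qquad v_t(x',-y)=\min\{u_t,u_{-t}\}(x',y).$$

Consequently

$$\int_{\mathbb R^d}|\nabla v_t|^2=\int_{\{y>0\}}\big(|\nabla u_t|^2+|\nabla u_{-t}|^2\big)=\int_{\mathbb R^d}|\nabla u|^2.$$

In the same way, $\|v_t\|=\|u\|$ and $|\{v_t\ne0\}|=|\{u\ne0\}|=1$. In particular $q(v_t)=0$.

Where $v_t$ vanishes, so does $u_t$ or $u_{-t}$. By Lemmas 3.2 and 2.3,

$$|K\cap\{v_t=0\}|\le|K\setminus(A-te)|+|K\setminus(A+te)|=o(t^2).$$

*Step 3: the nonlocal term.* The second summand in (5.2) is odd, and the frame is even. Hence, by (5.1),

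$$q(v_t,w_j)=\tfrac12\,q(u_t+u_{-t},w_j)=o(t).$$

Thus $\mathcal N(v_t)=o(t^2)$. Lemma 3.3 with $v=v_t$ now gives

$$|q(v_t,\psi)|\le o(t)\,\|\psi\|_{H^1},\qquad\text{uniformly for }\psi\in H(K).\tag{5.3}$$

On $\{y>0\}$ we have $p_t=(v_t-u_{-t})/(2t)$. The lemma follows from (5.1) and (5.3). $\square$

### 5.2. A strong maximum principle

Let $S=\{y\,\partial_yu>0\}$. This set is symmetric, because $\partial_yu$ is odd.

**Lemma 5.2.** *For every even $w\in H(A)$, we have $w\mathbf 1_S\in H(A)$ and $\nabla(w\mathbf 1_S)=\mathbf 1_S\nabla w$.*

*Proof.* Let $\chi\in H_c(A)$ vanish on $\{y<0\}$, and fix $\varepsilon>0$. Define

$$\psi_t=\frac{\chi^2}{p_t+\varepsilon},\qquad X_t=\Big\|\frac{\chi\,\nabla p_t}{p_t+\varepsilon}\Big\|.$$

Since $\chi$ is bounded, $\psi_t\in H^1$ and $\|\psi_t\|_{H^1}\le C(\chi,\varepsilon)(1+X_t)$. Since $p_t\psi_t\ge0$,

$$q(p_t,\psi_t)\le\int\nabla p_t\cdot\nabla\psi_t\le2X_t\|\nabla\chi\|-X_t^2.$$

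Lemma 5.1, with $K=K_0\cup\{\chi\ne0\}$, yields

$$X_t^2\le2X_t\|\nabla\chi\|+o(1)(1+X_t).$$

Hence $\limsup_{t\to0}X_t\le2\|\nabla\chi\|$, and

$$\limsup_{t\to0}\Big\|\nabla\Big(\chi\,\frac{p_t}{p_t+\varepsilon}\Big)\Big\|\le\|\nabla\chi\|+\limsup_{t\to0}X_t\le3\|\nabla\chi\|.$$

Let first $t\to0$ and then $\varepsilon\to0$. The functions $\chi p_t/(p_t+\varepsilon)$ converge in $L^2$ to $\chi\mathbf 1_S$. By lower semicontinuity,

$$\chi\mathbf 1_S\in H^1(\mathbb R^d),\qquad\|\nabla(\chi\mathbf 1_S)\|\le3\|\nabla\chi\|.$$

Using (2.1), we extend this to every $\chi\in H(A)$ that vanishes on $\{y<0\}$.

Now take $\chi=\theta(y)w$, where $\theta$ is smooth, vanishes for $y\le0$, and equals $1$ for $y\ge\delta$. This shows that $w\mathbf 1_S\in H^1(\{y>\delta\})$ for every $\delta>0$. Two Sobolev functions have the same gradient a.e. on the set where they agree. So the gradient of $w\mathbf 1_S$ is $\mathbf 1_S\nabla w$, and $w\mathbf 1_S\in H^1(\{y>0\})$. Since $w\mathbf 1_S$ is even, the lemma follows. $\square$

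**Proposition 5.3.** *Either $u>0$ a.e. in $A$, or $u<0$ a.e. in $A$.*

*Proof.* By Lemma 5.2, $u\mathbf 1_S\in H(A)$, and for every even $w\in H(A)$,

$$q(u\mathbf 1_S,w)=q(u,w\mathbf 1_S)=0.$$

For odd $w$, the left-hand side vanishes by parity. Thus $u\mathbf 1_S$ is either zero or an optimal function. By Lemma 3.2, either $|A\cap S|=0$ or $|A\setminus S|=0$.

Recall that $\nabla u=0$ a.e. outside $A$. In the first case, therefore, $\partial_yu\le0$ a.e. in $\{y>0\}$. In the second case, $\partial_yu\ge0$ a.e. there. For a.e. $x'$, the function $u(x',\cdot)$ is even, belongs to $H^1(\mathbb R)$, and tends to zero at infinity. So $u\ge0$ in the first case and $u\le0$ in the second. Lemma 3.2 makes the inequality strict a.e. in $A$. $\square$

*Proof of Theorem 1.1.* Suppose that an optimal set violates (1.2). It is then a gap set. By Propositions 4.1 and 5.3, some gap set $A$ has an optimal function $u$ that is positive a.e. in $A$.

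Let $\varphi\ge0$ be an eigenfunction for $\widetilde\lambda_1(A)$. Since $\widetilde\lambda_1(A)\le\widetilde\lambda_{k-1}(A)<\lambda$, we obtain

$$0=q(u,\varphi)=\big(\widetilde\lambda_1(A)-\lambda\big)\int_Au\varphi\,dx<0,$$

a contradiction. $\square$

## 6. Two balls do not minimize $\lambda_{d+2}$

For a smooth potential $V$ on $\mathbb R$, we write

$$h_V(f,g)=\int_{\mathbb R}(f'g'+Vfg)\,ds,\qquad h_V(g)=h_V(g,g).$$

### 6.1. Binding of two harmonic wells

**Lemma 6.1.** *There are a smooth potential $V$, a function $f\in C_c^\infty(\mathbb R)$ and a three-dimensional space $G\subset C_c^\infty(\mathbb R)$ such that*

$$\int_{\mathbb R}e^{-V}ds=\sqrt\pi\,(1+e^{-2}),\qquad h_V(f)<\|f\|^2,\qquad h_V(g)<3\|g\|^2\quad\text{for all }g\in G\setminus\{0\}.$$

*Proof.* Let $L$ be large. Below, $c$ and $C$ are positive constants independent of $L$. Put

$$\varepsilon=e^{-L^2/4},\qquad\delta=\varepsilon^{2/3},\qquad\alpha=1-\delta,$$

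$$\rho_1=\alpha e^{-\alpha^2s^2},\qquad\rho_2=e^{-2-(s-L)^2},\qquad V=-\log(\rho_1+\rho_2).$$

The integral of $e^{-V}$ has the required value. Let $V_i=-\log\rho_i$ and $P_i=V_i-V$, so that

$$P_1=\log(1+\rho_2/\rho_1),\qquad P_2=\log(1+\rho_1/\rho_2).$$

The functions $g_1=\sqrt{\rho_1}$ and $g_2=s\sqrt{\rho_1}$ are orthogonal eigenfunctions of $-\partial_s^2+V_1$. Their eigenvalues are

$$\alpha-\log\alpha=1+O(\delta^2),\qquad3\alpha-\log\alpha=3-2\delta+O(\delta^2).$$

The function $g_3=\sqrt{\rho_2}$ is an eigenfunction of $-\partial_s^2+V_2$, with eigenvalue $3$.

For $|s-L/2|\le1/L$, both $\rho_1$ and $\rho_2$ are at least $c\varepsilon$. Since $\log(1+t)\ge(\log2)\min\{t,1\}$,

$$\int P_i\rho_i\,ds\ge(\log2)\int\min\{\rho_1,\rho_2\}\,ds\ge\frac{c\varepsilon}L,\qquad i=1,2.\tag{6.1}$$

Hence, for large $L$,

$$h_V(g_1)-\|g_1\|^2\le C\varepsilon^{4/3}-\frac{c\varepsilon}L<0.\tag{6.2}$$

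Next, let $b_{ij}=h_V(g_i,g_j)-3\int g_ig_j$. The eigenvalue equations and (6.1) give

$$b_{11}\le-c,\qquad b_{22}\le-c\delta,\qquad b_{33}\le-c\varepsilon/L,$$

and also

$$b_{12}=-\int sP_1\rho_1,\qquad b_{13}=-\int P_2\sqrt{\rho_1\rho_2},\qquad b_{23}=-\int sP_2\sqrt{\rho_1\rho_2}.$$

We have $0\le P_1\rho_1\le\sqrt{\rho_1\rho_2}$, because $\log(1+t)\le\sqrt t$. We have $0\le P_2\le3+(s-L)^2$, because $\rho_1+\rho_2\le2$. Completing the square and using $\delta L^2\to0$, we find

$$\sqrt{\rho_1\rho_2}\le C\varepsilon\,e^{-(s-s_0)^2/2},\qquad s_0=\frac L{1+\alpha^2}.$$

Therefore $|b_{ij}|\le CL^3\varepsilon$ for $i\ne j$, and

$$\frac{b_{ij}^2}{b_{ii}b_{jj}}\le CL^7\varepsilon^{1/3}\longrightarrow0\qquad\text{as }L\to\infty.$$

Fix $L$ so large that (6.2) holds and the matrix $(b_{ij})$ is negative definite. Both properties persist when $g_1,g_2,g_3$ are multiplied by a cutoff equal to $1$ on a large enough interval. We let $f$ be the first of the resulting functions, and $G$ their span. $\square$

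### 6.2. Solids of revolution

We use the expansion $j_\nu=\nu+a\nu^{1/3}+O(\nu^{-1/3})$, where $a$ is a constant [20, §10.21(vii)]. For fixed $\theta$ and $d\to\infty$, it gives

$$j_{d/2}\sim\frac d2,\qquad j^2_{d/2-\theta}=j_{d/2}^2-\theta d+o(d),\qquad\Big(\frac{j_{d/2-1}}{j_{d/2}}\Big)^d\to e^{-2}.\tag{6.3}$$

The volume $\omega_n$ of the unit ball of $\mathbb R^n$ satisfies $\omega_{d-1}/\omega_d\sim\sqrt{d/(2\pi)}$.

*Proof of Theorem 1.2.* Take $V,f,G$ from Lemma 6.1. Let $I$ be a bounded open interval containing the supports of $f$ and of all functions in $G$. Put $n=d-1$, $s=x\sqrt{d/2}$ and $R(x)=e^{-V(s)/n}$. Define

$$\Omega_d=\{(x,z)\in\mathbb R\times\mathbb R^n:\ s\in I,\ |z|<R(x)\}.$$

This set is bounded, open and connected.

*Step 1: the volume.* We have $|\Omega_d|=\omega_n\sqrt{2/d}\int_Ie^{-V}ds$. By (6.3),

$$\lim_{d\to\infty}\frac{|\Omega_d|}{|\Theta_d|}=\frac{\int_Ie^{-V}ds}{\sqrt\pi\,(1+e^{-2})}<1.$$

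*Step 2: the eigenvalue.* Let $\phi_0,\dots,\phi_n$ be the first $n+1$ normalized Dirichlet eigenfunctions of the unit ball of $\mathbb R^n$. Here $\phi_0$ is radial, and $\phi_i$ is $z_i$ times a radial function for $i\ge1$. By (6.3), their eigenvalues are

$$\Lambda_0=j^2_{(d-3)/2}=j_{d/2}^2-\frac{3d}2+o(d),\qquad\Lambda_i=j^2_{(d-1)/2}=j_{d/2}^2-\frac d2+o(d)\quad(i\ge1).$$

Let $Z=z\cdot\nabla+n/2$. Integration by parts gives $\int\phi_i\,Z\phi_i=0$ and

$$\|Z\phi_i\|^2=\|z\cdot\nabla\phi_i\|^2-\frac{n^2}4\le\Lambda_i-\frac{n^2}4=o(d^2).$$

For $g\in C_c^\infty(I)$, the function

$$U_{i,g}(x,z)=g(s)\,R(x)^{-n/2}\,\phi_i\big(z/R(x)\big)$$

belongs to $H_0^1(\Omega_d)$. It satisfies $\|U_{i,g}\|^2=\int g(s)^2dx$ and

$$\|\nabla U_{i,g}\|^2=\int\Big[\frac d2\,g'(s)^2+\Big(\frac{\Lambda_i}{R^2}+\Big(\frac{R'}R\Big)^2\|Z\phi_i\|^2\Big)g(s)^2\Big]dx.$$

Uniformly for $s\in I$, we have $(R'/R)^2=O(1/d)$ and $\Lambda_iR^{-2}=\Lambda_i+\frac d2V(s)+o(d)$. Hence, uniformly in $i$ and $g\neq0$,

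$$\frac{\|\nabla U_{i,g}\|^2}{\|U_{i,g}\|^2}=\Lambda_i+\frac d2\,\frac{h_V(g)}{\|g\|^2}+o(d).$$

By Lemma 6.1, for large $d$ this quotient is smaller than $j_{d/2}^2$ on the three-dimensional space $\{U_{0,g}:g\in G\}$. The same is true on each of the lines $\mathbb R\,U_{i,f}$, $1\le i\le n$.

These subspaces have different parities under the reflections $z_i\mapsto-z_i$. They are therefore mutually orthogonal, both in $L^2$ and for the Dirichlet integral. Their sum has dimension $3+n=d+2$, so

$$\lambda_{d+2}(\Omega_d)<j_{d/2}^2=\lambda_{d+2}(\Theta_d).\qquad\square$$

## Appendix A. Remarks on the remaining dimensions

In every dimension, a gap can be closed by removing part of the nodal set. This does not decide (1.2) for the original set, but it shows that the minimum in (1.1) is always attained by a set satisfying (1.2).

**Proposition A.1.** *Let $d,k\ge2$. Every optimal set $\Omega$ for (1.1) contains an optimal set that satisfies (1.2).*

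*Proof.* Assume $\lambda_{k-1}(\Omega)<\lambda_k(\Omega)=\lambda$. Let $u$ be a $k$-th eigenfunction and $D_0=\{u\ne0\}$. Then $u$ is an eigenfunction of every quasi-open set $D$ with $D_0\subset D\subset\Omega$. Let $F(D)$ be the $(k-1)$-th eigenvalue of $D$ on the orthogonal complement of $u$.

It suffices to find $D$ with $F(D)=\lambda$. Indeed, we then have $\lambda_{k-1}(D)=\lambda_k(D)=\lambda$, and $|D|=1$ by the minimality of $\lambda$.

The set $D_0$ is the disjoint union of the quasi-open sets $\{\pm u>0\}$, on which $|u|$ is a positive eigenfunction. So $\lambda_1(D_0)=\lambda$, and $F(\Omega)<\lambda\le F(D_0)$. Moreover, $F$ is continuous along increasing sequences $(D_n)$, because $\bigcup_nH_0^1(D_n)$ is dense in $H_0^1(\bigcup_nD_n)$.

We claim that for every $\varepsilon>0$ there is $r>0$ such that, for all $D$ as above and all balls $B$ of radius $r$,

$$F\big(D\cup(\Omega\cap B)\big)<\lambda\quad\Longrightarrow\quad F(D)\le\lambda+\varepsilon.\tag{A.1}$$

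Let $w_1,\dots,w_{k-1}$ be orthonormal eigenfunctions of $D\cup(\Omega\cap B)$, orthogonal to $u$, with eigenvalues $\mu_j<\lambda$. They satisfy $\|w_j\|_{L^\infty}\le C(d,\lambda)$ [10, Example 2.1.8]. If $r$ is small, there is a Lipschitz cutoff $\zeta$, equal to $1$ on $B$, with arbitrarily small $H^1$ norm. Testing the equation with $\zeta^2w_j$ gives

$$\|\nabla(\zeta w_j)\|^2=\int(|\nabla\zeta|^2+\mu_j\zeta^2)\,w_j^2\,dx\le C\|\zeta\|_{H^1}^2.$$

The projections of $(1-\zeta)w_j$ onto the orthogonal complement of $u$ thus belong to $H_0^1(D)$, and lie within $C\|\zeta\|_{H^1}$ of $w_j$ in $H^1$. The min-max principle gives (A.1).

Suppose now that $F(D_{n-1})\ge\lambda$. Cover $\mathbb R^d$ by a sequence of balls $B_i$ with the radius corresponding to $\varepsilon=1/n$. Add the sets $\Omega\cap B_i$ to $D_{n-1}$ one at a time. By continuity, $F$ drops below $\lambda$ after finitely many steps. Let $D_n$ be the last set before this happens.

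By (A.1), $\lambda\le F(D_n)\le\lambda+1/n$. The increasing union $D=\bigcup_nD_n$ therefore satisfies $F(D)=\lambda$. $\square$
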